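\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\NC}{\mathrm{NC}^1}
\newcommand{\mNC}{\mathrm{mNC}^1}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\mBW}{\mathrm{mBWBP}}
\newcommand{\FOp}{\mathrm{FO}^+}
\newcommand{\FOR}{\mathrm{FO}^+[\mathrm{Reg},\mathrm{Arb}]}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathbb E}

\title{Barrington's Theorem Fails without Negation}
\author{Claude}
\date{Autonomous unpublished manuscript}

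\begin{document}
\maketitle

\begin{abstract}
We study monotone circuits and monotone branching programs of bounded width, which are the non-uniform counterpart of monotone regular languages. We show that for every fixed $w\geq 2$, computing the majority of $n$ bits in width $w$ requires size $2^{\Omega(n^{1/(w-1)})}$. This is optimal up to a factor $\log n$ in the exponent. Barrington's theorem therefore has no monotone version: $\mBW\neq\mNC$, which answers a question raised by Grigni and Sipser in 1992. The proof is a switching lemma for programs with partially ordered states, where the length of a longest chain plays the role of depth. We also show that the monotone width hierarchy is strict, and that polynomial-size circuits of bounded width for majority need almost linearly many negations. Finally, positive first-order logic cannot express majority, even with arbitrary numerical predicates and a quantifier for every monotone regular language.
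\end{abstract}

\section{Introduction}

Finite automata and shallow circuits are closely related. Programs over aperiodic monoids compute exactly the functions of $\AC$ \cite{BT88}. Programs over arbitrary finite monoids, that is, branching programs of bounded width and polynomial size, compute exactly the functions of $\NC$. The second statement is Barrington's theorem \cite{Bar89}. Its best known consequence is that a constant number of bits of memory suffices to compute majority in polynomially many steps.

Such correspondences need not survive the removal of negation. On the aperiodic side, Kuperberg \cite{Kup23} found a monotone aperiodic language $K$ that is not definable in $\FOp$, the negation-free fragment of first-order logic on words. On the side of arbitrary monoids, the problem was posed by Grigni and Sipser \cite{GS92}. They introduced the class $\mBW$ of functions with monotone branching programs of bounded width and polynomial size. It is contained in the class $\mNC$ of functions with monotone circuits of logarithmic depth, and they asked whether the inclusion is proper. The natural candidate is majority, which lies in $\mNC$ \cite{AKS83,Val84}. They proved that Barrington's gadget has no monotone analogue, and that monotone branching programs for majority have size $\Omega(n^2)$, whatever their width. To our knowledge, no superpolynomial lower bound in this model was known for any function of $\mNC$.
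\medskip

We address two questions.
\begin{itemize}
\item In complexity theory: does Barrington's theorem hold without negation? More precisely, what is the cost of computing majority monotonically in width $w$?
\item In logic: since $K$ is regular, one can try to repair $\FOp$ by adding all monotone regular languages as quantifiers. With negation and numerical predicates, regular quantifiers give all of $\NC$ \cite{BIS90}. What do they give without negation?
\end{itemize}

\subsection*{Contributions}

Our main result answers the first question.

\begin{thm}\label{thm:main}
Fix $w\geq 2$. The least size of a monotone circuit of width $w$ computing the majority of $n$ bits is
\[
\text{at least }\ 2^{\Omega(n^{1/(w-1)})}\qquad\text{and at most }\ 2^{O(n^{1/(w-1)}\log n)}.
\]
The same bounds hold for monotone branching programs of width $w$. In particular, $\mBW\subsetneq\mNC$.
\end{thm}

The bounds are those known for monotone circuits of \emph{depth} $w$ \cite{KPPY84,Bop86}. They do not follow from them, because monotone programs of bounded width compute functions outside $\AC$ (Example~\ref{ex:rail}).

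We prove the lower bound in a more general model, where the states at each step form an arbitrary finite poset and the transitions are monotone. Our main tool, Theorem~\ref{thm:simplify}, shows that such a program simplifies under random restrictions as a circuit of bounded depth does. The depth is replaced by the height of the posets, and the number of states only enters through its logarithm.

This has several further consequences. Polynomial size for majority requires width $(1-o(1))\log n/\log\log n$. The monotone width hierarchy is strict, whereas with negation it collapses. Functions of $\mBW$ have polylogarithmic total influence, so they cannot even approximate majority. The lower bound also tolerates many negations: a circuit of width $w$ and polynomial size for majority contains $\Omega(n/\log^w n)$ of them.

For the second question, we show that the extended logic defines exactly $\mBW$, so that it cannot express majority.

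\subsection*{Related works}

\noindent\textbf{Monotone versus positive:}
Ajtai and Gurevich \cite{AG87} showed that negation is needed to define some monotone first-order properties of finite structures. The study of this phenomenon on words started in \cite{Kup23} and was continued in \cite{KM24}. Much stronger gaps between monotone and general circuits are now known \cite{CO23,CGRSS25}, and several monotone classes above $\mNC$ have been separated \cite{KW90,GS95}. These results use functions that are hard for $\mNC$, so they do not separate it from a subclass.
\medskip

\noindent\textbf{Totally ordered states:}
The closest earlier results concern programs of bounded width with an additional geometric constraint. Grid graphs and upward planar monotone circuits of constant width characterize $\AC$ \cite{BLMS98,BLMS99}. So do programs of constant width whose states are \emph{totally} ordered and whose transitions preserve this order \cite{DMRTV21}. The latter are also called monotone branching programs, but they differ from those of \cite{GS92}. In all these cases the relevant monoids are aperiodic. Under a partial order, the transitions can act on an antichain as an arbitrary group, and this is the difficulty that we have to overcome.
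\medskip

\noindent\textbf{Random restrictions:}
We follow the level-by-level scheme of H{\aa}stad \cite{Has86}. Lemma~\ref{lem:switch} is Razborov's encoding proof of the switching lemma \cite{Raz95,Bea94}, stated under the hypotheses that it actually uses. Enclosing all runs between two extreme ones and waiting for them to meet is a familiar idea in monotone coupling \cite{PW96}. The new step is Lemma~\ref{lem:key}, which shows that these meetings provide what the encoding proof needs.

\subsection*{Notations and prerequisites}

Logarithms are in base $2$, and $[i,j]=\{i,\dots,j\}$. The cube $\{0,1\}^n$ is ordered componentwise. We set $\MAJ_n(x)=1$ if $x$ contains more than $n/2$ ones, and $\MAJ_n(x)=0$ otherwise. All complexity classes are non-uniform.

A \emph{restriction} $\rho\in\{0,1,*\}^n$ fixes some variables, and the others are its \emph{stars}. A restriction \emph{extends} $\rho$ if it agrees with $\rho$ on the variables that $\rho$ fixes. A \emph{completion} of $\rho$ is an extension without stars. We write $\rho^0$ and $\rho^1$ for the completions that set all stars to $0$ and to $1$ respectively. Two restrictions are \emph{consistent} if they have a common extension, and then $\rho\cup\sigma$ is the least one. The function $g|_\rho$ is obtained from $g$ by fixing variables according to $\rho$.

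Under the distribution $\R_p$, each variable is independently a star with probability $p$, and otherwise receives a uniform bit. Drawing from $\R_p$, and then from $\R_{p'}$ on the remaining stars, amounts to drawing from $\R_{pp'}$.

For a function $g$ from $\{0,1\}^n$ to a finite set, $\DT(g)$ is the least depth of a decision tree for $g$. A \emph{term of width $d$} is a restriction that fixes at most $d$ variables. A branch of a decision tree is viewed as a term. A \emph{decision list of width $d$} is a sequence of terms of width $d$, each with an output value, such that every input extends one of them. Its value on $x$ is the output of the first term that $x$ extends. A decision tree of depth $d$ gives a decision list of width $d$.

\section{Monotone programs}

\subsection{Programs with ordered states}

\begin{defi}
A \emph{monotone program} on $n$ variables consists of finite posets $Q_0,\dots,Q_\ell$, called \emph{layers}, and of maps
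\[
\delta_i:Q_{i-1}\times\{0,1\}^n\to Q_i\qquad(1\leq i\leq \ell)
\]
that are nondecreasing in both arguments. The layer $Q_0$ is a singleton, and $Q_\ell=\{0<1\}$. The layers are regarded as disjoint, and their elements are called \emph{nodes}.

The \emph{run} on input $x$ from a node $u\in Q_j$ is defined by $u_j(x)=u$ and $u_i(x)=\delta_i(u_{i-1}(x),x)$ for $i>j$. The program outputs the last node of the run from the node of $Q_0$.

We speak of an \emph{$(h,k,S)$-program}, where $k\geq 1$ and $S>n$, if:
\begin{itemize}
\item every chain in a layer has at most $h$ elements (the \emph{height} is at most $h$),
\item for every node $q$, the map $\delta_i(q,\cdot)$ depends on at most $k$ variables,
\item there are at most $S$ nodes.
\end{itemize}
\end{defi}

Variables can be read any number of times. By induction on $i$, the node $u_i(x)$ is nondecreasing in both $u$ and $x$.

\begin{exa}
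Let $L$ be a regular language over a powerset alphabet that is \emph{monotone} \cite{Kup23}, i.e.\ closed under replacing a letter by a superset. Order the states of its minimal automaton by inclusion of the languages they accept. The transitions are then nondecreasing in the state and in the letter. So the words of $L$ of a given length are recognized by a monotone program of bounded height.
\end{exa}

\begin{exa}\label{ex:rail}
Take four states $\bot<\mathit{even},\mathit{odd}<\top$, where $\mathit{even}$ and $\mathit{odd}$ are incomparable. Start in $\mathit{even}$ and read pairs of variables $(x_i,y_i)$. The pair $11$ sends every state to $\top$, and the other pairs fix $\bot$ and $\top$. The pair $00$ sends both middle states to $\bot$, the pair $01$ fixes them, and the pair $10$ exchanges them. Accept in $\mathit{odd}$ and $\top$. This is a monotone program of height $3$. When $y_i=1-x_i$ for all $i$, it computes the parity of $x$, so its function is not in $\AC$.
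\end{exa}

\subsection{Circuits and branching programs}

A \emph{monotone circuit of width $w$} is a sequence of nonempty layers of at most $w$ gates each, with an output gate in the last layer. A gate is the conjunction or the disjunction of two arguments. Each argument is a gate of the previous layer, a variable, or a constant. The size is the number of gates.

A \emph{monotone branching program of width $w$} is a simple directed graph whose vertices are arranged in nonempty layers of at most $w$ vertices each. Every edge goes from one layer to the next, and is labelled by a variable or by the constant $1$. An input is accepted if there is a path of edges evaluating to $1$ from a given source in the first layer to a given sink in the last one. The size is the number of vertices.

For bounded width and polynomial size, both models define the class $\mBW$, which is contained in $\mNC$ \cite{GS92}.

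\begin{lem}\label{lem:models}
Let $w\geq 2$. A function of $n$ variables that has a monotone circuit or branching program of width $w$ and size $s$ is computed by a $(w+1,w^2,S)$-program, with $S=2^ws+n+3$.
\end{lem}

\begin{proof}
For a circuit, a node records the set of true gates of a layer. For a branching program, it records the set of vertices of a layer that are reachable from the source. These sets are ordered by inclusion, so chains have at most $w+1$ elements, and each step is monotone. A step reads at most $2w\leq w^2$ variables in the first case, and at most $w^2$ in the second. We add an initial node and a final layer $\{0<1\}$ that reads off the output.
\end{proof}

\subsection{Normal form and ranks}

A program is \emph{normal} if every layer $Q_i$ with $i\geq 1$ has a least node $\bot_i$ and a greatest node $\top_i$, with $\bot_i\neq\top_i$. The node of $Q_0$ is called both $\bot_0$ and $\top_0$.

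\begin{lem}\label{lem:normal}
A non-constant function computed by an $(h,k,S)$-program is computed by a normal $(h,k,S)$-program.
\end{lem}

\begin{proof}
Let $u$ be the initial node. In layer $i$, keep only the nodes $q$ with $u_i(0^n)\leq q\leq u_i(1^n)$. By monotonicity, the maps $\delta_i$ send kept nodes to kept nodes. Both final nodes are kept, since the function is not constant. It remains to delete all layers that precede the last singleton layer.
\end{proof}

In a normal $(h,k,S)$-program, we assign a \emph{rank} to every node outside $Q_0$. We set $\rk\bot_i=0$ and $\rk\top_i=h-1$. For another node $q\in Q_i$, $\rk q$ is the largest number of elements of a chain in $Q_i\setminus\{\bot_i,\top_i\}$ with maximum $q$, so that $\rk q\in[1,h-2]$. The rank is strictly increasing on each layer. In particular:
\begin{equation}\label{eq:rank}
\text{if } q\leq q' \text{ and } \rk q\geq\rk q', \text{ then } q=q'.
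\end{equation}

When we fix some variables of a normal program, we keep all its nodes and their ranks. The result is again a normal program.

\section{Selectors}

The usual switching lemma applies to a list of short terms that is given in advance. We will need to choose the terms as a function of the restriction.

\begin{defi}\label{def:selector}
Let $g$ be a function from $\{0,1\}^n$ to a finite set. A \emph{selector of width $d$} for $g$ assigns to each restriction $\rho$ a term $T(\rho)$ of width $d$, consistent with $\rho$, such that:
\begin{itemize}
\item[(force)] $g$ is constant on the completions of $\rho\cup T(\rho)$,
\item[(stable)] if $\rho'$ extends $\rho\cup T(\rho)$, then $T(\rho')=T(\rho)$.
\end{itemize}
\end{defi}

\begin{exa}\label{ex:list}
A decision list of width $d$ has a selector of width $d$: let $T(\rho)$ be the first term of the list that is consistent with $\rho$.
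\end{exa}

In general the term $T(\rho)$ need not determine $g$ by itself. It only has to do so together with $\rho$.

\begin{lem}\label{lem:switch}
If $g$ has a selector of width $d\geq 1$, then for all $j\geq 1$,
\[
\Pr_{\rho\sim\R_p}\big[\DT(g|_\rho)\geq j\big]\leq(18pd)^j .
\]
\end{lem}

\begin{proof}
We may assume that $18pd<1$. Given $\rho$, we build a decision tree for $g|_\rho$ as follows. If $T(\rho)$ fixes no star of $\rho$, then $g|_\rho$ is constant by (force), and we stop. Otherwise we query all stars of $\rho$ that $T(\rho)$ fixes, add the answers to $\rho$, and repeat.

Suppose that $\DT(g|_\rho)\geq j$, and choose a branch of this tree with $m\geq j$ queries. The queries come in disjoint nonempty blocks $B_1,\dots,B_c$, with answers $\pi_1,\dots,\pi_c$. Let $\rho_i=\rho\cup\pi_1\cup\dots\cup\pi_{i-1}$, and let $\sigma_i$ be the assignment that $T(\rho_i)$ gives to $B_i$. Thus $\rho_i\cup T(\rho_i)=\rho_i\cup\sigma_i$. Define
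\[
\eta_i=\rho_i\cup\sigma_i\cup\sigma_{i+1}\cup\dots\cup\sigma_c .
\]
By (stable), $T(\eta_i)=T(\rho_i)$.

We encode $\rho$ by $\eta_1$ and an advice string. For each queried variable in turn, the advice gives its position among the variables of the term that caused the query, the answer it received, and a bit telling whether it ends its block. There are at most $(4d)^m$ advice strings with $m$ entries.

This encoding is injective. Indeed, from $\eta_i$ we compute $T(\eta_i)=T(\rho_i)$. The advice then gives $B_i$ and $\pi_i$, and replacing $\sigma_i$ by $\pi_i$ yields $\eta_{i+1}$. Once all blocks are known, we recover $\rho$ by turning them back into stars.

The restriction $\eta_1$ has $m$ fewer stars than $\rho$, so $\Pr[\rho]=\big(\frac{2p}{1-p}\big)^m\Pr[\eta_1]$. For a fixed advice string, the probabilities $\Pr[\eta_1]$ sum to at most $1$. Since $p<1/18$ and $9pd<1/2$, the probability to be bounded is at most
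\[
\sum_{m\geq j}\Big(\frac{8pd}{1-p}\Big)^m\leq\sum_{m\geq j}(9pd)^m\leq 2(9pd)^j\leq(18pd)^j.\qedhere
\]
\end{proof}

\section{Simplification of monotone programs}

This section proves our main technical result.

\begin{thm}\label{thm:simplify}
Let $f$ be computed by an $(h,k,S)$-program with $h\geq 3$. Let $t\geq 1$ be an integer, and
\[
p=\frac1{36k\,(36t)^{h-3}} .
\]
For $\rho\sim\R_p$, with probability at least $1-S^32^{-t}$, the function $f|_\rho$ has a decision list of width $t$.
\end{thm}

\subsection{Proof sketch}

A program has no layers of gates that could be removed one after the other. Instead, we consider windows of ranks $[a,b]$, and ask when and on which side a run first leaves the window. We show that these questions have shallow decision trees after a random restriction, by induction on the number of ranks in the window.

A run may cross the window many times before leaving it, and may carry out an arbitrary group computation meanwhile. The point is that we never need to follow this computation. Under a restriction $\rho$, all runs lie between those on $\rho^0$ and $\rho^1$. Suppose that the upper run is the first to leave, through the top. At the last time when it had rank $a$, all runs were squeezed into one node, which is therefore determined by $\rho$ alone. From then until its exit, the upper run stayed in the smaller window $[a+1,b]$. By induction, this last stretch is forced by a short term. These terms form a selector, and Lemma~\ref{lem:switch} applies.

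When the window contains every rank except the two extreme ones, the answers to these questions give a decision list for the program.

\subsection{Exit functions}

We fix a normal $(h,k,S)$-program. A \emph{window} is a pair of integers $a,b$ with $1\leq a\leq b+1\leq h-1$. We write it $[a,b]$, and its \emph{length} is $b-a+1$. Windows of length $0$ are allowed, and are distinguished by the value of $a$.

\begin{defi}
Let $u\in Q_j$ with $j<\ell$, and let $[a,b]$ be a window. For an input $x$, let $\tau$ be the least index $i>j$ such that $\rk u_i(x)>b$ or $\rk u_i(x)<a$. The \emph{exit function} $E_{u,[a,b]}$ maps $x$ to $(\tau,\uparrow)$ in the first case, and to $(\tau,\downarrow)$ in the second.
\end{defi}

The two cases are exclusive, and $\tau$ exists because the final nodes have ranks $0$ and $h-1$. The rank of $u$ itself plays no role. If the window has length $0$, then $\tau=j+1$, so the exit function has a decision tree of depth at most $k$.

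\begin{lem}\label{lem:key}
Let $[a,b]$ be a window of positive length. Assume that for every non-final node $v$, the functions $E_{v,[a+1,b]}$ and $E_{v,[a,b-1]}$ have decision trees of depth at most $d$. Then for every non-final node $u$, the function $E_{u,[a,b]}$ has a selector of width $d$.
\end{lem}

\begin{proof}
We fix these decision trees once and for all. Let $u\in Q_j$, and let $\rho$ be a restriction. Every completion $y$ of $\rho$ satisfies
\[
u_i(\rho^0)\leq u_i(y)\leq u_i(\rho^1)\qquad\text{for all } i\geq j.
\]
Let $\tau$ be the least index $i>j$ such that $\rk u_i(\rho^1)>b$ or $\rk u_i(\rho^0)<a$. It exists, since either $u_\ell(\rho^1)=\top_\ell$ or $u_\ell(\rho^0)=\bot_\ell$. By minimality of $\tau$,
\begin{equation}\label{eq:inside}
a\leq\rk u_i(y)\leq b\qquad\text{for all } j<i<\tau\text{ and all completions } y \text{ of }\rho.
\end{equation}

\noindent\textbf{Upper case}: $\rk u_\tau(\rho^1)>b$.

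Let $r$ be the last index with $j<r<\tau$ and $\rk u_r(\rho^1)=a$, or $r=j$ if there is none. Let $v=u_r(\rho^1)$. We claim that
\begin{equation}\label{eq:meet}
u_r(y)=v\qquad\text{for all completions } y\text{ of }\rho.
\end{equation}
This is clear if $r=j$. Otherwise $u_r(y)\leq v$, and $\rk u_r(y)\geq a=\rk v$ by \eqref{eq:inside}, so \eqref{eq:rank} applies.

Strictly between $r$ and $\tau$, the run on $\rho^1$ has its ranks in $[a+1,b]$. Hence $E_{v,[a+1,b]}(\rho^1)=(\tau,\uparrow)$. We let $T(\rho)$ be the branch followed by $\rho^1$ in the tree of $E_{v,[a+1,b]}$. It has width $d$ and is consistent with $\rho$.

Let $y$ be a completion of $\rho\cup T(\rho)$. Its run from $u$ passes through $v$ by \eqref{eq:meet}, and $E_{v,[a+1,b]}(y)=(\tau,\uparrow)$ because $y$ follows the branch $T(\rho)$. Therefore
\begin{equation}\label{eq:shape}
u_r(y)=v,\qquad a+1\leq\rk u_i(y)\leq b\ \text{ for } r<i<\tau,\qquad\rk u_\tau(y)>b.
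\end{equation}
Together with \eqref{eq:inside}, this gives $E_{u,[a,b]}(y)=(\tau,\uparrow)$, which proves (force).

Now let $\rho'$ extend $\rho\cup T(\rho)$. Both $(\rho')^0$ and $(\rho')^1$ satisfy \eqref{eq:inside} and \eqref{eq:shape}. So the construction for $\rho'$ finds the same index $\tau$, and falls in the upper case. By \eqref{eq:shape} for $(\rho')^1$, it finds the same index $r$ and the same node $v$. Finally, $(\rho')^1$ follows the branch $T(\rho)$ in the tree of $E_{v,[a+1,b]}$. Thus $T(\rho')=T(\rho)$, which proves (stable).
\medskip

\noindent\textbf{Lower case}: $\rk u_\tau(\rho^1)\leq b$, so that $\rk u_\tau(\rho^0)<a$.

Let $r$ be the last index with $j<r<\tau$ and $\rk u_r(\rho^0)=b$, or $r=j$ if there is none. Let $v=u_r(\rho^0)$, and let $T(\rho)$ be the branch followed by $\rho^0$ in the tree of $E_{v,[a,b-1]}$. By the symmetric argument, every completion $y$ of $\rho\cup T(\rho)$ satisfies
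\[
u_r(y)=v,\qquad a\leq\rk u_i(y)\leq b-1\ \text{ for } r<i<\tau,\qquad\rk u_\tau(y)<a.
\]
With \eqref{eq:inside}, this proves (force). If $\rho'$ extends $\rho\cup T(\rho)$, these properties hold for both $(\rho')^0$ and $(\rho')^1$. So $\rho'$ has the same index $\tau$, and it falls in the lower case because $\rk u_\tau((\rho')^1)<a$. It then has the same $r$, the same $v$ and the same branch, which proves (stable).
\end{proof}

\subsection{From exit functions to a decision list}

\begin{lem}\label{lem:list}
If all functions $E_{u,[1,h-2]}$ have decision trees of depth at most $t$, then the function computed by the program has a decision list of width $t$.
\end{lem}

\begin{proof}
Leaving the window $[1,h-2]$ upwards means reaching some $\top_i$, and leaving it downwards means reaching some $\bot_i$. Given an input $x$, say that an index $j<\ell$ is \emph{rising} if $E_{\bot_j,[1,h-2]}(x)$ has direction $\uparrow$, and \emph{falling} if $E_{\top_j,[1,h-2]}(x)$ has direction $\downarrow$. The index $0$ is rising or falling, since $\bot_0=\top_0$. Let $j$ be the largest index that is rising or falling.

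We claim that for $j<i\leq\ell$, the run on $x$ from $\bot_i$ rejects and the run from $\top_i$ accepts. This is clear for $i=\ell$. For $j<i<\ell$, the index $i$ is not rising, so the run from $\bot_i$ reaches some $\bot_{i'}$ with $i'>i$. It therefore rejects, by downward induction. The argument for $\top_i$ is symmetric.

If $j$ is rising, the run from $\bot_j$ reaches some $\top_i$ with $i>j$, so it accepts. By monotonicity, the run from every node of $Q_j$ accepts, and the program outputs $1$. Symmetrically, if $j$ is falling, the program outputs $0$.

The decision list is now as follows. For $j=\ell-1,\dots,0$ in this order, list the branches of the tree of $E_{\bot_j,[1,h-2]}$ with direction $\uparrow$, with output $1$. Then, for the same $j$, list the branches of the tree of $E_{\top_j,[1,h-2]}$ with direction $\downarrow$, with output $0$.
\end{proof}

\subsection{The induction}

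\begin{proof}[Proof of Theorem~\ref{thm:simplify}]
The statement is trivial if $f$ is constant, so by Lemma~\ref{lem:normal} we may assume that the program is normal. We may also assume that $h\leq S$. Indeed, the height is at most $S$, and a decision list of width $t$ remains one under a further restriction.

We draw $\rho$ in $h-2$ stages. Let $d_0=k$, and $d_i=t$ for $i\geq 1$. Stage $i$ applies $\R_{p_i}$ to the remaining stars, where $p_i=1/(36d_{i-1})$. The product of the $p_i$ is $p$. Say that stage $i$ \emph{succeeds} if, after it, all exit functions for windows of length $i$ have decision trees of depth at most $d_i$. The corresponding property for $i=0$ holds at the start.

Suppose that the stages before stage $i$ have succeeded. We apply Lemma~\ref{lem:key} to the program restricted by these stages. Every exit function for a window of length $i$ has a selector of width $d_{i-1}$. By Lemma~\ref{lem:switch}, the probability that its depth is at least $t$ after stage $i$ is at most $(18p_id_{i-1})^t=2^{-t}$. There are at most $Sh$ such functions.

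Hence all stages succeed, except with probability at most $Sh^22^{-t}\leq S^32^{-t}$. In that case Lemma~\ref{lem:list}, applied to the restricted program, gives the decision list.
\end{proof}

One more stage, using Example~\ref{ex:list} and Lemma~\ref{lem:switch}, gives a decision tree.

\begin{cor}\label{cor:tree}
Let $f$ be computed by an $(h,k,S)$-program with $h\geq 3$, let $t\geq1$ be an integer, and let $p=1/(36k(36t)^{h-2})$. For all $j\geq 1$,
\[
\Pr_{\rho\sim\R_p}\big[\DT(f|_\rho)\geq j\big]\leq 2^{-j}+S^32^{-t}.
\]
\end{cor}

\section{Barrington's Theorem}

\subsection{The lower bound for majority}

\begin{lem}\label{lem:balanced}
Let $0<p<1$ and $\rho\sim\R_p$. With probability at least $(n+1)^{-2}$, the following holds: if $\MAJ_n|_\rho$ has a decision list of width $d\geq 1$, then $pn<4d$.
\end{lem}

\begin{proof}
The value $m=\lfloor(n+1)p\rfloor$ is a most likely number of stars, so it occurs with probability at least $1/(n+1)$. Given $m$ stars, the value $\lfloor(n-m)/2\rfloor$ is a most likely number of ones, so it also occurs with probability at least $1/(n+1)$.

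For such a restriction, making $\MAJ_n$ constant requires fixing at least $(m-1)/2$ further variables. The first term of a decision list makes its function constant, so $m\leq 2d+1$. Hence $pn<m+1\leq 4d$.
\end{proof}

\begin{thm}\label{thm:lower}
If an $(h,k,S)$-program with $h\geq 3$ computes $\MAJ_n$, then
\[
n\leq 4k\,(216\log S)^{h-2}.
\]
\end{thm}

\begin{proof}
Let $t=\lfloor 5\log S\rfloor+1\leq 6\log S$, and let $p$ be as in Theorem~\ref{thm:simplify}. The failure probability in that theorem is less than $S^{-2}\leq(n+1)^{-2}$. So some restriction satisfies the conclusions of both Theorem~\ref{thm:simplify} and Lemma~\ref{lem:balanced}. This gives $n<4t/p=4k(36t)^{h-2}$.
\end{proof}

By Lemma~\ref{lem:models}, a monotone circuit or branching program of width $w\geq2$ and size $s$ for $\MAJ_n$ satisfies
\begin{equation}\label{eq:tradeoff}
n\leq 4w^2\big(216\log(2^ws+n+3)\big)^{w-1}.
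\end{equation}
For fixed $w$, this is the lower bound of Theorem~\ref{thm:main}. Since majority has monotone formulas of logarithmic depth \cite{AKS83,Val84}, we obtain $\mBW\subsetneq\mNC$.

\subsection{The upper bound}

We recall the standard monotone formulas of depth $w$ for threshold functions \cite{KPPY84}, and check that they can be evaluated in width exactly $w$.

Let $\theta_j(X)$ state that at least $j$ variables of $X$ are true. If $X$ is partitioned into $X_1,\dots,X_m$, then
\[
\theta_j(X)=\bigwedge_{j_1+\dots+j_m=j-1}\ \bigvee_{i=1}^m\theta_{j_i+1}(X_i)
=\bigvee_{j_1+\dots+j_m=j}\ \bigwedge_{i=1}^m\theta_{j_i}(X_i),
\]
where the $j_i$ range over natural numbers. Take $m=\lceil n^{1/(w-1)}\rceil$, and pad the input with zeros to length $m^{w-1}$. Expand recursively $w-1$ times into equal parts, using the two identities alternately and starting with the first. Each expansion multiplies the size by at most $m(n+1)^m$. After merging adjacent gates of the same kind, we obtain an alternating formula of depth $w$ for $\MAJ_n$. It has a conjunction at the root, variables and constants at the leaves, and size $2^{O(n^{1/(w-1)}\log n)}$.

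A formula of depth $w$ is evaluated by a circuit of width $w$. One gate per layer accumulates the value of the root, while the other $w-1$ evaluate its children one after the other.

For branching programs, a conjunction is obtained by putting programs in series, which does not increase the width. In particular, a conjunction of leaves has width $1$. For a disjunction, we place the programs one after the other and add two paths labelled $1$, one starting at the new source and one ending at the new sink. Each program is entered from the first path and exits into the second, so the width increases by $2$. A disjunction of leaves has width $2$, using edges from the first path directly to the second. By induction, an alternating formula of depth $w$ with a conjunction at the root has width at most $w$.

Both simulations multiply the size by $O(w)$. This completes the proof of Theorem~\ref{thm:main}.

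\subsection{The width hierarchy}

\begin{cor}
Monotone circuits or branching programs of polynomial size for $\MAJ_n$ have width at least $(1-o(1))\log n/\log\log n$.
\end{cor}

\begin{proof}
If $w\leq\log n$ and $s$ is polynomial, then \eqref{eq:tradeoff} gives $\log n\leq(w+1)(\log\log n+O(1))$.
\end{proof}

Width $O(\log n)$ is sufficient, by evaluating the formulas of \cite{Val84} as above.

\begin{cor}
For every $w\geq 2$, some family of functions has monotone circuits and branching programs of width $w+1$ and polynomial size, but none of width $w$ and polynomial size.
\end{cor}

\begin{proof}
Take the majority of the first $m=\lfloor\log n/\log\log n\rfloor^w$ variables. By Theorem~\ref{thm:main}, width $w+1$ allows size $2^{O(m^{1/w}\log m)}=n^{O(1)}$. Width $w$ requires size $2^{\Omega(m^{1/(w-1)})}$, which is superpolynomial in $n$.
\end{proof}

\subsection{Total influence}

The \emph{total influence} $\Inf(f)$ is the expected number of coordinates $i$ such that flipping $x_i$ changes $f(x)$, for uniform $x$. Circuits of depth $d$ and size $S$ have total influence $O(\log S)^{d-1}$ \cite{LMN93,Bop97}. We obtain the same bound for height $d+1$.

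\begin{thm}\label{thm:influence}
If $f$ is computed by an $(h,k,S)$-program with $h\geq 3$, then $\Inf(f)\leq 72k\,(180\log S)^{h-2}$.
\end{thm}

\begin{proof}
Apply Corollary~\ref{cor:tree} with $t=\lfloor 4\log S\rfloor+1\leq 5\log S$. Summing over $j\in[1,n]$ gives $\E[\DT(f|_\rho)]\leq 1+n/S\leq 2$. We have $\E[\Inf(f|_\rho)]=p\,\Inf(f)$, and the total influence of a function is at most its decision tree depth. Hence $\Inf(f)\leq 2/p$.
\end{proof}

As in \cite{OW07}, an influence bound rules out approximation of majority.

\begin{cor}
For fixed $w\geq2$, a monotone circuit or branching program of width $w$ that agrees with $\MAJ_n$ on $9/10$ of the inputs has size $2^{\Omega(n^{1/(2w-2)})}$.
\end{cor}

\begin{proof}
Let $f$ be its function, and let $X=\sum_i(2x_i-1)$. Since $f$ is monotone, $\Inf(f)=\E[(2f-1)X]$. We have $\E|X|\geq\sqrt{n/2}$ and $\E[X^2]=n$. By the Cauchy--Schwarz inequality, the inputs where $f\neq\MAJ_n$ contribute at most $\sqrt{n/10}$ to $\E|X|$. So $\Inf(f)\geq\sqrt{n/2}-2\sqrt{n/10}\geq 0.07\sqrt n$. We conclude by Lemma~\ref{lem:models} and Theorem~\ref{thm:influence}.
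\end{proof}

\subsection{Circuits with few negations}

We now allow negation gates, whose argument is a variable or a gate of the previous layer. By Barrington's theorem, majority then has circuits of bounded width and polynomial size. We show that they need almost one negation per variable.

\begin{thm}
Suppose that $\MAJ_n$ has a circuit of width $w\geq 2$ and size $s$ with $\nu$ negation gates. Let $S=2^ws+n+3$. Then
\[
n\leq 12\,(\nu+1)\,w^3\,(288\log S)^w .
\]
In particular, $\nu=\Omega(n/\log^w n)$ if $w$ is fixed and $s$ is polynomial.
\end{thm}

\begin{proof}
At most $\nu$ layers contain a negation. The other layers form at most $\nu+1$ stretches of consecutive layers. Choose a stretch, a gate of its last layer, and values for the gates of the layer that precedes the stretch. The value of the chosen gate is then a function of the input, computed by a $(w+1,w^2,S)$-program. There are at most $2^ws\leq S$ such functions.

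Let $t=\lfloor 7\log S\rfloor+1\leq 8\log S$ and $p=1/(36w^2(36t)^{w-1})$. By Corollary~\ref{cor:tree}, all these functions have decision trees of depth at most $t$ under $\rho\sim\R_p$, except with probability at most $S(1+S^3)2^{-t}<S^{-2}$. So this event holds for some $\rho$ that also satisfies the conclusion of Lemma~\ref{lem:balanced}.

Under this restriction, we evaluate the circuit from left to right. A stretch costs at most $wt$ queries, and a layer with a negation costs at most $2w$. Hence $\DT(\MAJ_n|_\rho)\leq 3(\nu+1)wt$. Lemma~\ref{lem:balanced} gives $n<12(\nu+1)wt/p=12(\nu+1)w^3(36t)^w$.
\end{proof}

\section{Positive first-order logic with regular quantifiers}

We return to words over a powerset alphabet $\mathcal P(P)$, as in \cite{Kup23}. A word of length $n$ is a vector of $n|P|$ bits, so a language is a family of Boolean functions. We only consider words of length at least $2$.

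\begin{defi}
The logic $\FOR$ has the syntax
\[
\varphi,\psi:=a(x)\mid N(\bar x)\mid\varphi\vee\psi\mid\varphi\wedge\psi\mid Q_L\,\bar y.(\varphi_1,\dots,\varphi_m).
\]
Here $a\in P$, and $N$ is any numerical predicate, that is, a relation on positions that depends only on the length of the word. The language $L$ is any monotone regular language over $\mathcal P([1,m])$.

To evaluate $Q_L\,\bar y.(\varphi_1,\dots,\varphi_m)$, list the values of the tuple $\bar y$ in lexicographic order, and write for each of them the letter $\{j\mid\varphi_j\text{ holds}\}$. The formula is true if the resulting word is in $L$.
\end{defi}

The quantifiers $\exists$ and $\forall$ are special cases, so this logic contains $\FOp$. It also defines every monotone regular language, including $K$.

\begin{thm}\label{thm:logic}
A language is definable in $\FOR$ if and only if it is in $\mBW$.
\end{thm}

\begin{proof}
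We show by induction that every formula is evaluated by monotone circuits of bounded width and polynomial size, one for each length and each valuation of its free variables. Atoms are variables or constants. For $\vee$ and $\wedge$, we keep the value of the first subformula while evaluating the second.

For $Q_L$, fix a nondeterministic automaton for $L$. We keep one gate per state, telling whether this state is currently reachable. For each value of $\bar y$, we evaluate $\varphi_1,\dots,\varphi_m$ in turn and keep the results. We then declare a state $q'$ reachable if there is a transition from a reachable state to $q'$ on a letter $B$ such that $\varphi_j$ holds for all $j\in B$. This update is a monotone circuit of constant size. It accepts the words that lie above some word of $L$, and these are the words of $L$ because $L$ is monotone.
\medskip

Conversely, consider monotone circuits of width $w$ and polynomial size. By padding, we may assume that for length $n$ there are exactly $n^c$ layers of $w$ gates, indexed by $c$-tuples $\bar y$, and that the output is the first gate of the last layer. A layer is described by its \emph{shape}, which is one of finitely many wirings with $2w$ formal inputs, and by the variables plugged into these inputs.

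Take one predicate for each shape and one for each formal input. Let $L$ consist of the words in which one can choose, at each position, one of the shapes present there, so that the resulting circuit outputs $1$. The formal inputs are set as the letters indicate, and the first layer receives zeros from the left. This language is monotone and regular. The shape of layer $\bar y$ is a numerical predicate. The value of its $j$-th formal input is $\bigvee_{a\in P}\exists x.\,N_{j,a}(\bar y,x)\wedge a(x)$, for suitable numerical predicates $N_{j,a}$. A single quantifier $Q_L$ over these formulas defines the language.
\end{proof}

If atoms $\neg a(x)$ are allowed, the second part of the proof applies to circuits with negated inputs. By Barrington's theorem, the logic then defines every language of $\NC$. Theorems~\ref{thm:main} and~\ref{thm:logic} show that this fails without negation, even for languages of $\mNC$.

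\begin{cor}
The language of words in which more than half of the positions satisfy $a$ is not definable in $\FOR$.
\end{cor}

\begin{rem}
Barrington's theorem is often stated as the existence of an $\NC$-complete regular language. In contrast, no monotone regular language is hard for $\mNC$, even under reductions computed by monotone circuits of constant depth and polynomial size. Each output bit of such a reduction has a monotone formula of constant depth and polynomial size, hence a circuit of bounded width. Composing as in the proof of Theorem~\ref{thm:logic} would place majority in $\mBW$.
\end{rem}

\subsection*{Conclusion}

Monotone programs of bounded width can perform group computations, as Example~\ref{ex:rail} shows. We have seen that random restrictions neutralize these computations, and that the height of the order on states then behaves like the depth of a circuit. This settles the monotone Barrington problem, with the right exponent for every width.

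Our bounds leave a factor $\log n$ in the exponent for fixed width. For polynomial size, they leave a factor $\log\log n$ in the width, and we do not know whether $\Omega(\log n)$ is necessary. A more structural question is whether every function of $\mBW$ is approximated, under the uniform distribution, by monotone circuits of constant depth and quasipolynomial size. This would mean that regular quantifiers add almost nothing to positive first-order logic on random words.

\end{document}
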